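# Closest Spacing of Eigenvalues of Random Band Matrices

Claude

*Autonomous unpublished manuscript*

## Abstract

How close are the two closest bulk eigenvalues of an $N\times N$ random band matrix of width $W$? We show that the law known for the Gaussian ensembles holds on the whole delocalized side $W\ge N^{1/2+\varepsilon}$ of the Anderson transition. The entries may be real or complex, and need not have a density. Here is a concrete case.

**Theorem.** *Cut a symmetric $N\times N$ matrix into $W\times W$ blocks, where $N^{1/2+\varepsilon}\le W\le N/3$. Fill the diagonal blocks and their cyclic neighbors with independent signs $\pm(3W)^{-1/2}$, subject to symmetry, and fill the others with zeros. Let $Z_N$ be the closest spacing of eigenvalues in a fixed compact interval $I\subset(-2,2)$, and let $\rho$ be the semicircle density. Then for every $x>0$,*
$$\Pr\Big(Z_N\Big(\frac{\pi^2N^3}{12}\int_I\rho^3\Big)^{1/2}>x\Big)\to e^{-x^2}.$$

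More generally, the smallest spacings form a Poisson process for every variance profile for which a local semicircle law, delocalization and quantum unique ergodicity hold. The lower tail of $Z_N$ is determined, with its constant, at every polynomially small scale.

## 1. Introduction

Vinson [V] found the law of the closest eigenvalue spacing for unitary invariant ensembles. The answer is the one obtained by pretending that consecutive spacings are independent. The proof uses explicit correlation functions, but the prediction makes sense for any disordered system in its delocalized phase.

Random band matrices are the standard test of such predictions beyond mean-field models. In one dimension their bulk eigenvectors are delocalized when $W\ge N^{1/2+\varepsilon}$ [YY, ER1]. For $W\ll\sqrt N$, localization and Poisson local statistics are known for broad classes of them [D, FZ]. We prove the prediction on the delocalized side.

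### 1.1. Statement of the Main Theorem

Let $H=(\sqrt{S_{ab}}\,\xi_{ab})$ be real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), of size $N$. The matrix $S$ is symmetric and doubly stochastic. The $\xi_{ab}$, $a\le b$, are independent, with mean $0$ and variance $1$, and each of their moments is bounded uniformly in $a,b,N$. If $\beta=2$, we assume $E\xi_{ab}^2=0$ for $a\ne b$.

Write $\lambda_1\le\dots\le\lambda_N$ for the eigenvalues and $u_1,\dots,u_N$ for orthonormal eigenvectors, real if $\beta=1$. Put
$$\rho(x)=\frac{\sqrt{4-x^2}}{2\pi},\qquad c_1=\frac{\pi^2}6,\qquad c_2=\frac{\pi^2}3,\qquad Z_N(I)=\min_{\lambda_i\in I}(\lambda_{i+1}-\lambda_i).$$

**Theorem 1 (Main Theorem, band version).** *Let $S$ be a one-dimensional band profile, admissible in the sense of [ER1], of width $W\ge N^{1/2+\varepsilon}$.*

*(a) Fix $A>0$ and a compact interval $I\subset(-2,2)$ of positive length. Uniformly for $\gamma\ge N^{-A}$,*
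$$\Pr(Z_N(I)\le\gamma)=(1+o(1))(1-e^{-\mu}),\qquad \mu=\frac{c_\beta}{\beta+1}N^{\beta+2}\gamma^{\beta+1}\int_I\rho^{\beta+2}.$$

*(b) The points $\big(\lambda_i,\,N^{(\beta+2)/(\beta+1)}(\lambda_{i+1}-\lambda_i)\big)$ converge in distribution to the Poisson process on $(-2,2)\times[0,\infty)$ with intensity $c_\beta\,\rho(x)^{\beta+2}u^\beta\,dx\,du$.*

Thus the closest spacing has order $N^{-3/2}$ for real matrices and $N^{-4/3}$ for complex ones. Part (a) also shows that a repeated eigenvalue in $I$ has probability smaller than every power of $N$.

The band structure enters only through three estimates. Call a quantity *negligible* if it is $O(N^{-C})$ for every $C$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

**Theorem 2 (Main Theorem, universal version).** *Suppose there is $\delta\in(0,\frac12]$ such that $\max S_{ab}\le N^{-\delta}$ and, for all $\kappa,\varepsilon>0$, the following hold w.o.p.*

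- **(H1)** *$\big|\#\{k:\lambda_k\in J\}-N\int_J\rho\big|\le N^\varepsilon$ for all intervals $J\subset[-2+\kappa,2-\kappa]$ with $|J|\le N^{\delta-1}$.*
- **(H2)** *$N|u_k(a)|^2\le N^\varepsilon$ for all $a$, whenever $|\lambda_k|\le2-\kappa$.*
- **(H3)** *$\big|N\sum_bS_{ab}\overline{u_k(b)}u_l(b)-1_{k=l}\big|\le N^{\varepsilon-\delta}$ for all $a$, whenever $|\lambda_k|,|\lambda_l|\le2-\kappa$.*

*Then conclusions (a) and (b) of Theorem 1 hold.*

Section 9 deduces (H1)–(H3) for band matrices from [ER1], so Theorem 2 implies Theorem 1. The hypotheses also hold when $S_{ab}\asymp1/N$ [EYY, ER2]. That case proves Conjecture 1.6 of [Zh] for real generalized Wigner matrices, with no condition on the support of the entries. For band matrices in higher dimensions (see [DYYY]) we know no proof of (H3) in this strength, and there our result is conditional.

### 1.2. Overall Strategy

Let $\mathcal R$ be a finite union of rectangles, of positive area and relatively compact in $(-2,2)\times[0,\infty)$. For $s>0$, put
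$$\mathcal G(H)=\#\Big\{i:\Big(\lambda_i,\frac{N(\lambda_{i+1}-\lambda_i)}s\Big)\in\mathcal R\Big\},\qquad \mu=Ns^{\beta+1}c_\beta\int_{\mathcal R}\rho(x)^{\beta+2}u^\beta\,dx\,du .$$
The limiting spacing density of the Gaussian ensembles behaves like $c_\beta u^\beta$ at the origin. Independent spacings would therefore make $\mathcal G$ approximately Poisson with mean $\mu$.

We have no formula for the moments of $\mathcal G$. Instead we resample a few entries of $H$, which gives a matrix $H'$ with the same law, and we compute moments conditionally on $H$.

**Theorem 3 (Moment Estimation Theorem).** *Assume the hypotheses of Theorem 2. Fix $A\ge1$, and let $N^{-A}\le s\le AN^{-1/(\beta+1)}$. There are a copy $H'$ of $H$, on the same probability space, and a decomposition $\mathcal G(H')=\mathcal G_0+\mathcal G_1$ into nonnegative integers, such that*
$$E\,\mathcal G_0=(1+o(1))\mu,\qquad E\,\mathcal G_1=o(\mu),$$
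*and, for each $k\ge1$,*
$$\mu^{-k}E\big[\mathcal G_0(\mathcal G_0-1)\cdots(\mathcal G_0-k+1)\,\big|\,H\big]\to1\quad\text{in probability.}$$

### 1.3. Proof that the Moment Estimation Theorem implies the Main Theorem

Suppose first that $\mu$ has a finite positive limit. By the method of moments, the conditional law of $\mathcal G_0$ converges in probability to the Poisson law with that mean. Since $\Pr(\mathcal G_1\ne0)\to0$, the law of $\mathcal G$ has the same limit. This holds for every $\mathcal R$, which gives (b) by [Kal, Theorem 16.16].

For (a), take $\mathcal R=I\times[0,1]$ and $s=N\gamma$, so that $Z_N(I)\le\gamma$ exactly when $\mathcal G\ge1$. It suffices to treat sequences along which $\mu$ converges in $[0,\infty]$. A finite positive limit was just treated, and an infinite limit follows by monotonicity in $\gamma$.

If $\mu\to0$, then $\Pr(\mathcal G\ge1)\le E\mathcal G=(1+o(1))\mu$. In the other direction,
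$$\Pr(\mathcal G_0\ge1\mid H)\ge E[\mathcal G_0\mid H]-\tfrac12E[\mathcal G_0(\mathcal G_0-1)\mid H].$$
The right side divided by $\mu$ tends to $1$ in probability. The left side is nonnegative, so Fatou's lemma completes the proof. ∎

### 1.4. Outline of Paper

Section 2 shows that, in the eigenbasis of $H$, resampling resembles the addition of a small GOE or GUE matrix. Section 3 reduces its effect on a cluster of eigenvalues to a small effective matrix. Section 4 proves rough repulsion bounds. The two main steps follow.

- Section 5 counts spacings slightly below the mean spacing. We couple $H$ optimally with a Gaussian matrix and observe that resampling both cannot improve the coupling.
- Section 6 proves a local limit theorem for the effective matrix at every polynomial resolution. Smoothness comes from the higher orders of perturbation theory, so no arithmetic information about the entries or eigenvectors is needed.

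Section 7 proves Theorem 3. Sections 8 and 9 are appendices.

We mention the closest earlier work. Poisson limits for the smallest spacings were proved for the GUE in [BB] and for the GOE in [FTW]. Bourgade [Bo] treated generalized Wigner matrices with smooth entries. Zhang [Zh] treated complex Wigner matrices whose entries take sufficiently many values. These are all mean-field models. Bulk universality for band matrices [YY, ER1] concerns the scale $1/N$. We know of no earlier determination of the order of their closest spacing for $N^{1/2+\varepsilon}\le W\le N^{1-\varepsilon}$, even with Gaussian entries.

Several ideas below have precedents. Quantum unique ergodicity as a route to universality comes from [BEYY2]. Driving two spectra with the same noise comes from [BEYY1]. Our optimality argument is related to the uniqueness theorems of [EHL] and [BH]. Differencing a characteristic function and comparing it with a Gaussian one is familiar for quadratic forms [BG], and our treatment of the remainder resembles that in [Be].

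## 2. Resampling the Entries

### 2.1. Conventions

Fix $\kappa$ so that the energies in $\mathcal R$ lie in $[-2+5\kappa,2-5\kappa]$. An index $k$ is *bulk* if $|\lambda_k|\le2-\kappa$.

The letter $L$ denotes a deterministic quantity with $\log^2N\le L\le N^{o(1)}$, which may increase from line to line. We write $x\prec y$ for $|x|\le Ly$. A bound that holds w.o.p. with a factor $N^\varepsilon$ for every $\varepsilon$ also holds w.o.p. with some $L$. The operator and Hilbert–Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$.

The letter $G$ denotes a GOE or GUE matrix with off-diagonal variance $1$ and diagonal variance $2/\beta$. When $\beta=1$, "Hermitian" means real symmetric.

We use two standard facts about independent centered summands $M_e$ of norm at most $b$.

- *Bernstein's inequality.* For Hermitian $N\times N$ matrices, $\|\sum M_e\|\prec\|\sum EM_e^2\|^{1/2}+b$ w.o.p. [T]. In a Hilbert space, $\|\sum M_e\|\prec(\sum E\|M_e\|^2)^{1/2}+b$ w.o.p. [P].
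- *Zaitsev's theorem* [Za], in coupling form. In $\mathbb R^d$, for each $t>0$, the sum can be coupled with a centered Gaussian vector of the same covariance so that they differ by more than $t$ with probability at most $Cd^{5/2}\exp(-t/(Cd^{5/2}b))$.

Let $n_0=E\#\{k:\lambda_k<-2+\kappa\}$. Changing one row and column changes this count by at most $2$. By the bounded differences inequality, the count is $n_0+O(L\sqrt N)$ w.o.p. Define deterministic locations $E_i$ by $n_0+N\int_{-2+\kappa}^{E_i}\rho=i$, and call $i$ *inner* if $|E_i|\le2-3\kappa$. Summing (H1) over adjacent intervals gives, w.o.p.,
$$\lambda_i-E_i\prec N^{-\delta}\quad\text{for all inner }i.\tag{1}$$
Truncation and Bernstein's inequality give, w.o.p.,
$$\max|\xi_{ab}|+\|H\|\prec1,\qquad \big\|\big(S_{ab}(|\xi_{ab}|^2-1)\big)\big\|+\big\|\big(S_{ab}(\xi_{ab}^2-E\xi_{ab}^2)\big)\big\|\prec N^{-\delta/2}.\tag{2}$$

Fix one factor $L_0=N^{o(1)}$ with which (H1)–(H3), (1) and (2) hold w.o.p. Call $H$ *typical* if they hold with this factor. We write $P_H$ and $E_H$ for conditioning on $H$. All conditional estimates are uniform over typical $H$.

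We measure eigenvalues in microscopic units:
$$X=NH,\qquad x_k=N\lambda_k,\qquad \Delta_k=x_{k+1}-x_k.$$

### 2.2. The Resampled Matrix

Let $N^{-\delta/5}\le\sigma\le1$ and $p=\sigma^2/(2N)$. For each entry $e=(a,b)$ with $a\le b$, take an independent copy $\xi_e'$ and an independent coin with probability $p$ of heads. Replace $\xi_e$ by $\xi_e'$ if the coin shows heads and $|\xi_e|,|\xi'_e|\le L_0$. This rule is symmetric in $\xi_e,\xi'_e$, so the resulting matrix $H'$ has the law of $H$. Primes on eigenvalues and spacings refer to $H'$.

Put $V=N(H'-H)$. For typical $H$, up to negligible errors,
$$E_HV=-\tfrac12\sigma^2H,\quad E_H|V_{ab}|^2=\tfrac12\sigma^2NS_{ab}(1+|\xi_{ab}|^2),\quad E_HV_{ab}^2=\tfrac12\sigma^2NS_{ab}(E\xi_{ab}^2+\xi_{ab}^2).\tag{3}$$
Write $V-E_HV=\sum_eV_e$, where $V_e$ is supported on the entry $e$ and its transpose. Under $P_H$, the $V_e$ are independent and centered, with entries $\prec N^{1-\delta/2}$.

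We will need to split this sum. For a set $\mathcal E$ of entries and $q\in[N^{-\delta/4},1]$, put $V_{\mathcal E}=\sum_{e\in\mathcal E}V_e$ and
$$S'_{ab}=\frac{E_H|(V_{\mathcal E})_{ab}|^2}{q\sigma^2N},\qquad S''_{ab}=1_{a\ne b}\frac{E_H(V_{\mathcal E})_{ab}^2}{q\sigma^2N}.$$
These entries are $\prec S_{ab}/q$, so $\|S'\|_2^2+\|S''\|_2^2\prec N^{1-\delta/2}$. Call $\mathcal E$ *$q$-balanced* if
$$\|S'-S\|+\|S''-(2-\beta)S\|\prec N^{-\delta/4}.\tag{4}$$

By (2) and (3), the set of all entries is $1$-balanced. For fixed $j$ and $q\le1/j$, there are $j$ disjoint $q$-balanced sets. Indeed, assign each entry independently to at most one of $j$ sets, with probability $q$ for each. By Bernstein's inequality, the resulting $S',S''$ differ in norm from those of the full set by $\prec(N^{-\delta}/q)^{1/2}$, w.o.p.

### 2.3. The Covariance in the Eigenbasis

For any matrix $Z$, with $\circ$ the entrywise product,
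$$E_H[V_{\mathcal E}\operatorname{Tr}ZV_{\mathcal E}]=q\sigma^2\,\mathcal CZ,\qquad \mathcal CZ=N(S'\circ Z+S''\circ Z^T).$$
The corresponding operator for $G$ is $\mathcal C_0Z=Z+(2-\beta)Z^T$.

**Lemma 4.** *Let $\mathcal E$ be $q$-balanced, let $k,l$ be bulk, and put $R=(\mathcal C-\mathcal C_0)(u_ku_l^*)$. Then $\|R\|_2^2\prec N^{1-\delta/2}$, and $u_{k'}^*Ru_{l'}\prec N^{-\delta/4}$ for all bulk $k',l'$.*

*Proof.* By (H2), the entries of $\mathcal C(u_ku_l^*)$ are $\prec|S'_{ab}|+|S''_{ab}|$. This gives the first bound.

The contribution of $S'$ to $u_{k'}^*\,\mathcal C(u_ku_l^*)\,u_{l'}$ is
$$N\sum_{a,b}\overline{u_{k'}(a)}u_k(a)\,S'_{ab}\,\overline{u_l(b)}u_{l'}(b).$$
The vectors on either side of $S'$ have norm $\prec N^{-1/2}$. By (4), replacing $S'$ by $S$ costs $\prec N^{-\delta/4}$. Now apply (H3) to the sum over $b$ and orthonormality to the sum over $a$. The result is $1_{k=k'}1_{l=l'}+O(LN^{-\delta})$. The contribution of $S''$ is treated in the same way if $\beta=1$, and is $\prec\|S''\|$ if $\beta=2$. ∎

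**Lemma 5.** *For any $n\le2N^{\delta/100}$ bulk indices, the $n\times n$ matrix $(u_k^*Vu_l)$ can be coupled under $P_H$ with $\sigma G$ so that their difference has norm $\prec\sigma^2+n^6N^{-\delta/4}$, w.o.p.*

*Proof.* The mean has norm $O(\sigma^2)$. Each $V_e$ contributes a summand of Hilbert–Schmidt norm $\prec nN^{-\delta/2}$, in dimension at most $n^2$. Zaitsev's theorem replaces their sum by a Gaussian vector, with error $\prec n^6N^{-\delta/2}$. By Lemma 4, its covariance differs from that of $\sigma G$ by $\prec\sigma^2n^2N^{-\delta/4}$ in norm. Correcting the covariance linearly moves the vector by $\prec n^3N^{-\delta/4}$. ∎

## 3. Controlling Clusters of Eigenvalues

The operator norm of $V$ is large, so we need a different norm. Choose boundedly many *centers* $y_\alpha$ with $|y_\alpha|\le(2-2\kappa)N$, and put
$$d_k=\big(1+\min_\alpha|x_k-y_\alpha|\big)^{-1/2},\qquad D=\sum_kd_ku_ku_k^*,\qquad \|V\|_*=\|DVD\|_2.$$
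By (H1), the sum of $d_k^2$ over bulk $k$ is $\prec1$. For the other indices, $d_k^2=O(1/N)$. Thus (H2) and completeness of the eigenbasis give $(D^2)_{aa}\prec1/N$. No information about edge eigenvectors is used.

It follows that $\|V_e\|_*\prec N^{-\delta/2}$, and that $\sum_{e\in\mathcal E}E_H\|V_e\|_*^2\prec q\sigma^2$ for $q$-balanced $\mathcal E$. Also $\|E_HV\|_*\prec\sigma^2$. Bernstein's inequality gives, w.o.p.,
$$\|V_{\mathcal E}\|_*\prec\sqrt q\,\sigma,\qquad\|V\|_*\prec\sigma.\tag{5}$$

For $0<g\le1$, a *$g$-cluster* is a maximal run $C$ of consecutive indices whose consecutive spacings $\Delta_k$ are less than $g$. Let $U$ have columns $u_k$, $k\in C$, and put $\Lambda=U^*XU$.

**Lemma 6.** *Suppose the eigenvalues of a $g$-cluster $C$ span an interval of length at most $1$, and one of them is a center. There is an analytic matrix function $Y(V)$ on the complex ball $\|V\|_*<cg^2$ with*
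$$Y(0)=\Lambda,\qquad Y'(0)V=U^*VU,\qquad \|Y^{(j)}(V)\|\le C_jg^{-2j}\quad(j\ge1).$$
*Derivatives are measured from $\|\cdot\|_*$ to $\|\cdot\|$. For Hermitian $V$, the matrix $Y(V)$ is Hermitian, and its eigenvalues are those of $X+V$ with indices in $C$.*

*If $C=\{k\}$ and $V$ is Hermitian with $\|V\|_*<cg$, the $k$th eigenvalue of $X+V$ is*
$$x_k+u_k^*Vu_k+\sum_{l\ne k}\frac{|u_k^*Vu_l|^2}{x_k-x_l}+O(\|V\|_*^3/g^2),\tag{6}$$
*and the sum is $O(\|V\|_*^2/g)$.*

*Proof.* We use the usual Riesz projection [Kat]. Take the circle whose diameter is the interval spanned by the cluster, extended by $g/2$ at each end. On this circle,
$$\|D^{-1}(z-X)^{-1}D^{-1}\|\le7/g.$$
Hence the Neumann series in
$$P=\frac1{2\pi\mathrm i}\oint(z-X-V)^{-1}dz$$
converges for $\|V\|_*<cg$, and $\|P-UU^*\|\le Cg^{-2}\|V\|_*$. For $\|V\|_*<cg^2$, define
$$Y=(U^*PU)^{-1/2}\,U^*(X+V)PU\,(U^*PU)^{-1/2}.\tag{7}$$

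For Hermitian $V$, the matrix $PU(U^*PU)^{-1/2}$ is an isometry onto the range of $P$. No eigenvalue crosses the circle along the segment from $X$ to $X+V$. This identifies the spectrum of $Y$. Since $U^*PU=1+O(\|V\|^2)$, the first derivative is as stated.

Let $y$ be the center in the cluster. The contour integral for $(X+V-y)P$ shows that $\|Y-y\|\le C$ on the complex ball. After decreasing $c$, Cauchy's estimates give the derivative bounds.

If $C=\{k\}$, the eigenvalue inside the circle is analytic for $\|V\|_*<cg$ and stays within $g/2$ of $x_k$. Cauchy's estimates and the second order perturbation formula give (6). ∎

By (H1), a unit interval in the bulk contains $\prec1$ eigenvalues. For a suitable $g=1/L$, the $g$-cluster of an inner index therefore has size $\prec1$ and diameter at most $1$. Lemma 6 and (5) show that, if $\sigma\le N^{-c}$ for a fixed $c>0$, then w.o.p.
$$x_i'-x_i\prec\sigma\quad\text{for all inner }i.\tag{8}$$

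## 4. Rough Bounds for Repulsion

From now on, the indices whose spacings we study satisfy $|E_i|\le2-4\kappa+o(1)$. They and their neighbors are inner. Put
$$\chi_m=m-1+\beta m(m-1)/2,$$
so that $\chi_2=\beta+1$ and $\chi_3=3\beta+2$.

**Lemma 7.** *For fixed $m\ge2$ and $N^{-\delta/5}\le r\le1$,*
$$\Pr(x_{i+m-1}-x_i\le r)\prec r^{\chi_m}.\tag{9}$$
*If also $r\le g=N^{-c}$ for a fixed $c>0$, then*
$$\Pr\big(\Delta_i\le r,\ \min(\Delta_{i-1},\Delta_{i+1})\le g\big)\prec r^{\beta+1}g.\tag{10}$$

*Proof.* Fix $c>0$, suppose $r\le N^{-c}$, and resample with $\sigma=\min(r^{2/3},N^{-c})$. By (8), the event $x'_{i+m-1}-x'_i\le r$ has negligible conditional probability unless $x_{i+m-1}-x_i\le L\sigma$. In that case the $m$ indices lie in one of the clusters used to prove (8).

By Lemmas 5 and 6, the new eigenvalues of this cluster agree w.o.p. with those of $\Lambda+\sigma G$, up to an error $L(\sigma^2+N^{-\delta/4})=o(r)$. Lemma 13 in the appendix gives, up to a negligible term,
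$$P_H(x'_{i+m-1}-x'_i\le r)\prec(r/\sigma)^{\chi_m}\,1\{x_{i+m-1}-x_i\le L\sigma\}.\tag{11}$$

Take expectations, recall that $H'$ has the law of $H$, and repeat with $L\sigma$ in place of $r$. After a number of steps depending only on $c$, the scale exceeds $N^{-c}$. The factors telescope to a bound $\prec(rN^c)^{\chi_m}$. This bound is trivial for $r>N^{-c}$. Since $c$ is arbitrary, (9) follows.

For (10), run the same iteration with $m=2$, keeping the condition on the neighboring spacing. By (8), each step relaxes that condition by at most $Lg$. We arrive at $L(r/g)^{\beta+1}$ times the probability that three specified consecutive eigenvalues lie within $Lg$ of each other. Now apply (9) with $m=3$. ∎

## 5. The First Moment

### 5.1. An Optimal Coupling

Let $\tilde H$ be the GOE or GUE matrix with doubly stochastic variance profile. It satisfies (H1) and (H2) by [EYY], and (H3) by orthogonality and (H2). All preceding results therefore apply to it. Tildes will refer to $\tilde H$. Put
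$$K=\lfloor N^{\delta/100}\rfloor,\qquad \tilde\imath=\lfloor N/2\rfloor,\qquad\rho_*=\rho(E_i),\qquad\tilde\rho_*=\rho(\tilde E_{\tilde\imath})=\rho(0)+o(1).$$

**Proposition 8.** *For each $i$, there is a coupling of $H$ and $\tilde H$ with*
$$E\sum_{k=0}^{K-1}\big(\rho_*\Delta_{i+k}-\tilde\rho_*\tilde\Delta_{\tilde\imath+k}\big)^2\prec1.$$

*Proof.* Let $\bar x$ be the average of $x_i,\dots,x_{i+K}$. Put $z_l=\rho_*(x_{i+l}-\bar x)$ for every $l$ for which $x_{i+l}$ exists, and define $\tilde z_l$ likewise. Let $v=(z_k-\tilde z_k)_{0\le k\le K}$. Choose the coupling to minimize $E|v|^2$, by taking an optimal coupling of the two vectors and extending it to the matrices.

The coordinates of $v$ sum to zero. For typical matrices, (H1) and (1) give
$$z_l=l-K/2+O(L),\qquad \tilde z_l=l-K/2+O(L)\qquad(|l|\le K^2).\tag{12}$$
In particular, $v_k\prec1$.

*Step 1: Resample both matrices.* Put $h=K^{-12}$. Resample $H$ with $\sigma=\sqrt h/\rho_*$, and $\tilde H$ with $\tilde\sigma=\sqrt h/\tilde\rho_*$. Use Lemma 5 to couple the two $(K+1)\times(K+1)$ blocks to the same $G$. The coupling error is $\prec h$. Put
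$$w_k=\rho_*(x'_{i+k}-x_{i+k})-\tilde\rho_*(\tilde x'_{\tilde\imath+k}-\tilde x_{\tilde\imath+k}).$$
The new value of $v$ is the projection of $v+w$ orthogonal to the constants. The resampled matrices form another coupling of the same two laws. Optimality therefore gives
$$0\le2E\langle v,w\rangle+E|w|^2.\tag{13}$$

Let $g_k$ be the minimum of $1$ and the four spacings adjacent to $x_{i+k}$ and $\tilde x_{\tilde\imath+k}$. Let $\Omega$ be the event that both matrices are typical and $g_k\ge h^{1/3}$ for $0\le k\le K$. By (9),
$$\Pr(\Omega^c)\prec Kh^{2/3},\qquad E[g_k^{-2};\Omega]\prec1.\tag{14}$$

By (8), the event $\Omega^c$ contributes $\prec K\sqrt h\cdot Kh^{2/3}=h$ to (13). Here atypical matrices contribute negligibly, because the relevant moments are polynomially bounded. On $\Omega$, the Gaussian terms in the two expansions (6) cancel, so $w_k\prec h/g_k$ w.o.p. Thus $E[|w|^2;\Omega]\prec Kh^2\le h$.

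*Step 2: Compute the drift.* Let $n=i+k$. For bulk $l\ne n$, Lemma 4 and (3) give
$$E_H|u_n^*Vu_l|^2=\sigma^2(1+O(LN^{-\delta/4})).$$
Also $\sum_{l\ne n}|x_n-x_l|^{-1}\prec1/g_k$.

To treat the remaining $l$, let $M=E_H[(V-E_HV)u_nu_n^*(V-E_HV)]$. With $S',S''$ taken for the full set of entries,
$$M_{ab}=\sigma^2N\Big(1_{a=b}\sum_cS'_{ac}|u_n(c)|^2+S''_{ab}\overline{u_n(a)}u_n(b)\Big).$$
By (H2), (H3) and (4), $\|M-\sigma^2\|_2\prec\sigma^2N^{1/2-\delta/4}$. Hence
$$\sum_l|u_l^*Mu_l-\sigma^2|\prec\sigma^2N^{1-\delta/4}.$$
For non-bulk $l$ we have $|x_n-x_l|\ge\kappa N$. It now follows from (6) that, on $\Omega$,
$$E_H(x_n'-x_n)=\sigma^2\Big(\sum_{l\ne n}\frac1{x_n-x_l}-\frac{\lambda_n}2\Big)+O\Big(\frac{L\sigma^3}{g_k^2}+\frac{L\sigma^2N^{-\delta/4}}{g_k}\Big).$$

The term $\lambda_n$ is constant across the window up to $LK/N$, and $v$ is orthogonal to the constants. Put $b_k=\sum_{l\ne k}(z_k-z_l)^{-1}$, summed over the whole spectrum. Substituting in (13), and using (14), gives
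$$-E\Big[\sum_{k=0}^Kv_k(b_k-\tilde b_k);\Omega\Big]\le L.\tag{15}$$

*Step 3: Remove the eigenvalues outside the window.* For $|l|>K^2$, replace $(z_k-z_l)^{-1}$ by $-z_l^{-1}$, which does not depend on $k$ and so contributes nothing. Do the same for $\tilde z$. By (H1), the error in $b_k$ is
$$\prec K\sum_{|l|>K^2}z_l^{-2}\prec1/K.$$
These terms contribute $\prec1$ to (15).

If $|l|\le K^2$ and $l\notin[0,K]$, then (12) gives
$$\frac1{z_k-z_l}-\frac1{\tilde z_k-\tilde z_l}\prec\frac1{g_k^2(k-l)^2}.$$
The sum of $(k-l)^{-2}$ over these pairs is $O(\log K)$. By (14), they also contribute $\prec1$.

*Step 4: Use convexity.* Symmetrizing the remaining terms of (15), we obtain
$$E\Big[\sum_{0\le k<l\le K}\frac{(v_l-v_k)^2}{(z_l-z_k)(\tilde z_l-\tilde z_k)};\Omega\Big]\prec1.$$
Every term is nonnegative. Keep those with $l=k+1$, whose denominators are $\prec1$ by (12). This proves the required bound on $\Omega$. The complement contributes $\prec K^2h^{2/3}\le1$. ∎

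### 5.2. Counting Moderately Small Spacings

From now on, fix
$$\theta=\delta/1000,\qquad\sigma=N^{-\theta}.$$
Let $\varphi(u)$ be the multiple of $e^{-\beta u^2/8}$ with $\int_0^\infty\varphi(u)u^\beta du=1$.

**Corollary 9.** *Uniformly in $i$,*
$$E\Big|\frac1{K\sigma^{\beta+1}}\sum_{k=0}^{K-1}\varphi(\Delta_{i+k}/\sigma)-c_\beta\,\rho(E_i)^{\beta+1}\Big|\to0.$$

*Proof.* By Proposition 8, replacing $\Delta_{i+k}$ by $\tilde\rho_*\tilde\Delta_{\tilde\imath+k}/\rho_*$ changes the normalized sum by $\prec\sigma^{-4}K^{-1/2}\prec N^{-\theta}$ in $L^1$. By Lemma 14(a) and dominated convergence, the expectation of the new sum is $c_\beta\rho_*^{\beta+1}+o(1)$. By Lemma 14(b), its standard deviation is $O(\sigma^{-3}K^{-1/2})$. ∎

## 6. A Local Limit Theorem for Clusters

With $A$ as in Theorem 3, put
$$\eta=\theta/4,\qquad J=\lceil(A+2)/\theta\rceil,\qquad g=N^{-\eta/(4J+4)}.$$
Fix a typical $H$ and boundedly many distinct $g$-clusters of inner indices, each of bounded size. Place a center in each.

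Let $Y$ and $\Lambda$ be the direct sums of their matrices from Lemma 6. Outside the ball of that lemma, an event of negligible probability, set $Y=\Lambda$. In this section $G$ is a direct sum of independent Gaussian blocks of the same sizes. Finally, put $\hat Y=Y+N^{-A-1}\hat G$, where $\hat G$ is an independent copy of $G$.

**Proposition 10.** *Uniformly over Borel sets $\mathcal S$, and up to a negligible term,*
$$\big|P_H(\hat Y\in\mathcal S)-\Pr(\Lambda+\sigma G\in\mathcal S)\big|\le N^{-\theta/3}\Pr(\Lambda+L\sigma G\in\mathcal S).$$

The main task is to prove that, for Hermitian block matrices $T$,
$$E_He^{\mathrm i\operatorname{Tr}TY}\ \text{ is negligible when }\ \sigma^{-1}\log^2N\le\|T\|_2\le N^{A+2}.\tag{16}$$
Write $t=\|T\|_2$ and $F(V)=t^{-1}\operatorname{Tr}TY(V)$. When $t$ is about $\sigma^{-j}$, the cancellation will come from the $j$th derivative of $F$.

### 6.1. Linear Phases

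A *link* between bulk indices $k,l$ is a matrix $\omega u_ku_l^*+\bar\omega u_lu_k^*$ with $|\omega|=1$. We require $\omega=\pm1$ if $\beta=1$ or $k=l$.

**Lemma 11.** *Let $\mathcal E$ be $q$-balanced, and put $\tau=\sqrt q\,\sigma$. Let $f_1,\dots,f_M$ be a fixed number of links, orthogonal in the Hilbert–Schmidt inner product. Let $\ell$ be a real linear functional on Hermitian matrices whose norm, dual to $\|\cdot\|_*$, is at most $N^{\delta/10}/\tau$. Put $\psi_e=E_He^{\mathrm i\ell(V_e)}$. Then*
$$\sum_{e\in\mathcal E}(1-|\psi_e|^2)\ge\frac{\tau^2}8\sum_\nu\ell(f_\nu)^2-1.$$

*Proof.* We have $\ell(V_e)=o(1)$ uniformly. Expanding the cosine shows that the left side is at least $\frac12\operatorname{Var}\ell(V_{\mathcal E})$.

Write $\ell(V)=\operatorname{Tr}ZV$. Let $Z'$ be the orthogonal projection of $Z$ onto the span of the links, and let $\ell'$ be its functional. The coefficients of $Z'$ are $O(\|\ell\|)$, and $\|Z'\|_2^2\ge\frac14\sum\ell(f_\nu)^2$.

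The matrix $R$ of Lemma 4 satisfies $\|R\|_*\prec N^{-\delta/4}$. To see this, use its entrywise bound when both indices are bulk, and its Hilbert–Schmidt bound otherwise. Evaluating both functionals at $V_{\mathcal E}$, we get
$$\operatorname{Var}\ell\ge2\operatorname{Cov}(\ell,\ell')-\operatorname{Var}\ell'=\tau^2\Big(\frac2\beta\|Z'\|_2^2+O(LN^{-\delta/4}\|\ell\|^2)\Big).$$
The error, multiplied by $\tau^2$, is $o(1)$. ∎

### 6.2. The Combinatorics of Paths

**Lemma 12.** *Fix $j\ge2$ and $M\ge1$, and let $\Phi=F^{(j)}(0)$. There are links $f_{r,\nu}$, for $1\le r\le j$ and $1\le\nu\le M$, orthogonal for each fixed $r$, such that*
$$\Phi(f_{1,\nu_1},\dots,f_{j,\nu_j})=a_{\nu_1}1\{\nu_1=\dots=\nu_j\},\qquad|a_\nu|\ge1/L.$$
*For $j=1$, there is a link $f_{1,1}$ with $|F'(0)f_{1,1}|\ge c$.*

*Proof.* Choose indices $i,i'$ in one cluster, possibly equal, with $|T_{i'i}|\ge ct$. Choose $\omega$ so that $\omega T_{i'i}>0$. For $j=1$, the link between $i$ and $i'$ with phase $\omega$ works.

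For $j\ge2$, choose $M$ paths
$$i=k_0^\nu,\ k_1^\nu,\ \dots,\ k_{j-1}^\nu,\ k_j^\nu=i'.$$
Take their intermediate indices all distinct, outside the chosen clusters, and at bounded distance from $i$. By (H1), their eigenvalues are within $L$ of $x_i$. Let $f_{r,\nu}$ link $k^\nu_{r-1}$ to $k^\nu_r$, with phase $\omega$ for $r=1$ and phase $1$ otherwise.

Put $V=\sum_rt_rf_{r,\nu_r}$ in (7), and work modulo $t_1^2,\dots,t_j^2$. A nonconstant term in the Neumann series for $U^*(z-X-V)^{-1}U$ corresponds to a walk from the cluster back to the cluster that uses each link at most once. Such a walk exists only if all the $\nu_r$ are equal, and then it traverses that whole path.

Suppose they all equal $\nu$. Then, for certain matrices $M_0,M_1$,
$$U^*PU=1+t_1\cdots t_jM_0,\qquad U^*(X+V)PU=\Lambda+t_1\cdots t_jM_1.$$
The coefficient of $t_1\cdots t_j$ in $Y$ is therefore $M_1-\frac12(M_0\Lambda+\Lambda M_0)$. Put $w(z)=\prod_{r=1}^{j-1}(z-x_{k_r^\nu})^{-1}$. The walk from $i$ to $i'$ contributes to the $(i,i')$ entry of this coefficient the amount
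$$\frac\omega{2\pi\mathrm i}\oint\frac{z-\frac12(x_i+x_{i'})}{(z-x_i)(z-x_{i'})}\,w(z)\,dz=\frac\omega2\big(w(x_i)+w(x_{i'})\big).$$
The reverse walk contributes the conjugate to the $(i',i)$ entry. The other clusters are unaffected. Hence
$$a_\nu=t^{-1}|T_{i'i}|\,\big(w(x_i)+w(x_{i'})\big).$$
The function $w$ has constant sign on the interval spanned by the cluster, and $|w|\ge1/L$ there. ∎

### 6.3. Proof of (16)

*Step 1: Choose the order.* If $t\le N^\eta/\sigma$, take $j=1$ and $\tau=\sigma$. Otherwise take
$$j=\Big\lfloor\frac{\log(tN^{-\eta})}{\log(1/\sigma)}\Big\rfloor,\qquad\tau=j^{-1/2}(tN^{-\eta})^{-1/j}.$$
In both cases $1\le j\le J$ and $\log^2N\le t\tau^j\le N^\eta$. If $j\ge2$, then $t\tau^j\asymp N^\eta$.

The number $q=\tau^2/\sigma^2$ lies between $\sigma^2/j$ and $1/j$. We may therefore choose disjoint $q$-balanced sets $\mathcal E_1,\dots,\mathcal E_j$. Write $V=V_0+V_1+\dots+V_j$, where $V_r=V_{\mathcal E_r}$ for $r\ge1$. These summands are independent.

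*Step 2: Take differences.* For $1\le r<j$, let $Q_r=V_r^\sharp-V_r$, where $V_r^\sharp$ is an independent copy of $V_r$. Applying the Cauchy–Schwarz inequality $j-1$ times gives
$$\big|E_He^{\mathrm itF(V)}\big|^{2^{j-1}}\le E_H\big|E_{V_j}e^{\mathrm it\Psi(V_j)}\big|,\tag{17}$$
where
$$\Psi(B)=\sum_{\epsilon\in\{0,1\}^{j-1}}(-1)^{j-1-|\epsilon|}F\Big(V_0+\sum_{r=1}^{j-1}(V_r+\epsilon_rQ_r)+B\Big).$$

Freeze everything except $V_j$. By (5), at negligible cost we may assume that $\|V_0\|_*\prec\sigma$, and that $\|V_r\|_*+\|Q_r\|_*\prec\tau$ for $1\le r<j$. Let $\Phi=F^{(j)}(0)$, and write
$$t\Psi(B)=t\Psi(0)+\ell(B)+\operatorname{Rem}(B),\qquad\ell(B)=t\,\Phi(Q_1,\dots,Q_{j-1},B).$$
The difference $\Psi(B)-\Psi(0)$ is an integral of $F^{(j)}$ over $[0,1]^j$. On the complex ball $\|B\|_*\le\tau N^\eta$, Lemma 6 therefore gives
$$\operatorname{Rem}(B)\prec t\,g^{-2j-2}\,\tau^{j-1}\cdot\tau N^\eta\cdot\sigma N^\eta\le N^{-\eta/2}.$$
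It also gives $\|\ell\|\prec N^{3\eta/2}/\tau$, so Lemma 11 applies to $\ell$.

*Step 3: Remove the remainder.* Fix an integer $n$, and let $\Pi$ be the Taylor polynomial of degree $n$ of $e^{\mathrm i\operatorname{Rem}}$. By Cauchy's estimates and (5), $E|\Pi(V_j)|^2=O(1)$. Replacing $e^{\mathrm i\operatorname{Rem}(V_j)}$ by $\Pi(V_j)$ changes the inner expectation in (17) by $\prec N^{-\eta n}$.

Expand
$$e^{\mathrm i\ell(V_j)}=\prod_{e\in\mathcal E_j}\big(\psi_e+(e^{\mathrm i\ell(V_e)}-\psi_e)\big).$$
The terms of this expansion are orthogonal. Each monomial of $\Pi(V_j)$ depends on at most $n$ of the $V_e$. Thus only terms with at most $n$ centered factors contribute to $E[\Pi(V_j)e^{\mathrm i\ell(V_j)}]$. The sum of their squared $L^2$ norms is at most
$$2^n\prod_e\Big(|\psi_e|^2+\tfrac12(1-|\psi_e|^2)\Big)\le2^n\exp\Big(-\tfrac12\sum_e(1-|\psi_e|^2)\Big).$$

Take the links of Lemma 12, with $M=1$ if $j=1$. Put $\Gamma_r=\frac\tau4\sum_\nu\zeta_{r,\nu}f_{r,\nu}$, where the $\zeta_{r,\nu}$ are independent real standard Gaussians. Lemma 11 gives
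$$\big|E_{V_j}[\Pi(V_j)e^{\mathrm i\ell(V_j)}]\big|\le C_n\exp\Big(-\frac{\tau^2}{32}\sum_\nu\ell(f_{j,\nu})^2\Big)=C_n\,E_{\Gamma_j}e^{\mathrm it\Phi(Q_1,\dots,Q_{j-1},\Gamma_j)}.$$

*Step 4: Replace the other arguments.* We replace $Q_{j-1},\dots,Q_1$ by $\Gamma_{j-1},\dots,\Gamma_1$, one at a time. Freeze all arguments except $Q_r$. They have norm $\prec\tau$ w.o.p., so the phase is a linear functional $\ell$ of $Q_r$ to which Lemma 11 applies. Thus
$$E_{Q_r}e^{\mathrm i\ell(Q_r)}=\prod_{e\in\mathcal E_r}|\psi_e|^2\le3\,E_{\Gamma_r}e^{\mathrm i\ell(\Gamma_r)}.$$
Both expectations always lie in $[0,1]$. We can therefore average this inequality over the frozen arguments, with negligible error.

Lemma 12 now turns (17) into
$$\big|E_He^{\mathrm itF(V)}\big|^{2^{j-1}}\le C_n\prod_{\nu=1}^ME\exp\big(\mathrm it(\tau/4)^ja_\nu\,\zeta_{1,\nu}\cdots\zeta_{j,\nu}\big)+LN^{-\eta n}.$$
If $j=1$, the product is at most $e^{-c\log^4N}$. If $j\ge2$, integrate out $\zeta_{j,\nu}$ and use $e^{-x^2/2}\le|x|^{-1/2}$. Each factor is then $\prec N^{-\eta/2}$. Since $M$ and $n$ are arbitrary and $j\le J$, this proves (16). ∎

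### 6.4. Proof of Proposition 10

Let $d$ be the real dimension of the space of block matrices. Lemmas 5 and 6 give a coupling in which, w.o.p.,
$$\|\hat Y-\Lambda-\sigma G\|\prec\sigma^2g^{-4}+N^{-\delta/4}\prec\sigma N^{-\theta/2}.$$
For $t\le\sigma^{-1}\log^2N$, the characteristic functions of $\hat Y$ and $\Lambda+\sigma G$ therefore differ by $\prec N^{-\theta/2}$.

The absolute values of both have negligible integrals over the remaining frequencies. For $\hat Y$ this follows from (16) when $t\le N^{A+2}$, and from the Gaussian term $N^{-A-1}\hat G$ when $t$ is larger. By Fourier inversion, the two densities differ everywhere by $\prec N^{-\theta/2}\sigma^{-d}$.

Both laws give negligible mass to the complement of a ball of radius $L\sigma$ about $\Lambda$. On this ball, the density of $\Lambda+L\sigma G$ is at least $c(L\sigma)^{-d}$. Integrating over $\mathcal S$ proves the proposition. ∎

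## 7. The Higher Moments of $\mathcal G$

We now prove Theorem 3, resampling with $\sigma=N^{-\theta}$.

### 7.1. Sorting the Indices

By (1), applied to $H'$, indices with $|E_i|>2-4\kappa$, or for which $E_i$ is undefined, contribute negligibly to $E\mathcal G(H')$. We restrict attention to the others.

Call $H$ *good* if it is typical and the $g$-clusters of these indices all have fewer than $m$ elements. By (9), we can fix $m$ so that $H$ is good except with probability $O(N^{-3A-1})$. Since $\mathcal G\le N$ and $\mu\ge cN^{1-3A}$, the exceptional event contributes $o(\mu)$.

Call $i$ *active* if $\Delta_i\le L_1\sigma$. By (8), we can fix $L_1=N^{o(1)}$, with $L_1\ge\log^2N$, so that an inactive index is counted in $\mathcal G(H')$ with negligible probability.

Call an active index *clean* if

- its $g$-cluster is exactly $\{i,i+1\}$, and
- $E_i$ is farther than $N^{-\delta/2}$ from the energy endpoints of the rectangles in $\mathcal R$.

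Lemma 7 gives
$$E\#\{\text{active}\}\prec N\sigma^{\beta+1},\qquad E\#\{\text{active but not clean}\}\prec gN\sigma^{\beta+1}.\tag{18}$$

For good $H$, let $\mathcal G_0$ be the number of clean indices counted in $\mathcal G(H')$. Otherwise let $\mathcal G_0=0$. Let $\mathcal G_1$ be the remainder.

### 7.2. Controlling the Indices that Are Not Clean

The eigenvalues of $Y$ and $\hat Y$ differ by at most $sN^{-1/2}$, w.o.p. For good $H$, Proposition 10 and Lemma 13 therefore give
$$P_H(\Delta_i'\le Cs)\prec(s/\sigma)^{\beta+1}$$
for each active $i$. By (18), the active indices that are not clean contribute $\prec gNs^{\beta+1}$ to the expectation. Hence $E\mathcal G_1=o(\mu)$.

### 7.3. The Main Contribution

For a cluster $\{i,i+1\}$, the eigenvalue gap of $\Lambda+\sigma G$ is the length of a Gaussian vector in $\mathbb R^{\beta+1}$. Its mean has length $\Delta_i$, and its coordinates are independent with variance $4\sigma^2/\beta$. For bounded $B$, the gap therefore lies in $sB$ with probability
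$$(s/\sigma)^{\beta+1}\Big(\varphi(\Delta_i/\sigma)\int_Bu^\beta du+O(s/\sigma)\Big).$$

Let $B_i$ be the section of $\mathcal R$ at energy $E_i$, and put $m_i=\int_{B_i}u^\beta du$. For clean $i$, (1) and (8) show that w.o.p. $B_i$ is also the section at $\lambda_i'$.

Apply Proposition 10 to the clusters of distinct clean indices $i_1,\dots,i_k$. To pass from $\hat Y$ to $Y$, enlarge and shrink each $B_i$ by $2N^{-1/2}$. We obtain
$$P_H(i_1,\dots,i_k\text{ are all counted})=(s/\sigma)^{k(\beta+1)}\Big(\prod_{r=1}^km_{i_r}\varphi(\Delta_{i_r}/\sigma)+O(N^{-\theta/4})\Big).\tag{19}$$

Put
$$\Sigma=(s/\sigma)^{\beta+1}\sum_{i\text{ clean}}m_i\varphi(\Delta_i/\sigma),\qquad \Theta=(s/\sigma)^{\beta+1}\#\{\text{active}\}.$$
By (18), $E\Theta\prec\mu$. By (18) and the decay of $\varphi$, extending the sum in $\Sigma$ to all indices changes it by $o(\mu)$ in $L^1$.

Divide the indices into blocks of length $K$. The number $m_i$ is constant on all but $O(1)$ blocks, and those blocks contribute $o(\mu)$. Apply Corollary 9 to the other blocks. Since the $E_i$ have density $N\rho$, we find that $\Sigma/\mu\to1$ in $L^1$.

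Summing (19) gives, for good $H$,
$$E_H[\mathcal G_0(\mathcal G_0-1)\cdots(\mathcal G_0-k+1)]=\Sigma^k+O\big(N^{-\theta/4}\Theta^k+(s/\sigma)^{\beta+1}\Sigma^{k-1}\big).$$
The last error accounts for repeated indices, and $(s/\sigma)^{\beta+1}=o(\mu)$. Dividing by $\mu^k$ gives convergence to $1$ in probability. For $k=1$ the convergence holds in $L^1$, so $E\mathcal G_0=(1+o(1))\mu$. This proves Theorem 3, and with it Theorem 2. ∎

## 8. Appendix: Two Facts About Gaussian Matrices

The first fact is a repulsion bound of the kind studied in [APSSS].

**Lemma 13.** *Fix $m\ge2$. Let $\Lambda$ be a real diagonal matrix of size $n\prec1$, and let $r=O(\sigma)$. Up to a negligible term, the probability that $\Lambda+\sigma G$ has $m$ eigenvalues in some interval of length $r$ is $\prec(r/\sigma)^{\chi_m}$.*

*Proof.* Since $\|G\|\prec1$ w.o.p., it suffices to consider $L\sigma/r$ deterministic intervals $[y-r,y+r]$. Suppose one of them contains $m$ eigenvalues. Let $Q$ be the $n\times m$ matrix of their orthonormal eigenvectors.

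By the Cauchy–Binet formula, some set $B$ of $m$ rows has $|\det Q_B|^2\ge n^{-m}$. Since $\|Q_B\|\le1$, this implies $Q_BQ_B^*\ge n^{-m}$. The $B\times B$ block of $(\Lambda+\sigma G-y-\mathrm ir)^{-1}$ then has imaginary part at least $n^{-m}/(2r)$. Its inverse has norm at most $2rn^m$.

By the Schur complement formula, this inverse is $\sigma G_{BB}$ plus a matrix independent of $G_{BB}$. The block $G_{BB}$ has a bounded density in dimension $\chi_m+1$. For each $y$ and $B$, the probability is therefore $\prec(r/\sigma)^{\chi_m+1}$. Sum over $y$ and $B$. ∎

For the second fact we use a known result. A single bulk spacing of the GOE or GUE, rescaled by the local density, converges in law to the Gaudin–Mehta distribution, uniformly in its index [EY, M]. This distribution has density $u^\beta q(u)$, where $q$ is continuous and $q(0)=c_\beta$ [M]. Log-concavity of spacings, which we also use, is studied in [J].

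**Lemma 14.** *(a) For $0\le k<K$, the density of $\tilde\rho_*\tilde\Delta_{\tilde\imath+k}$ is $u^\beta q_N(u)$. The functions $q_N$ are uniformly bounded, and $q_N(u)\to c_\beta$ whenever $N\to\infty$ and $u\to0$, uniformly in $k$.*

*(b) For bounded smooth $f$, we have $\operatorname{Var}\sum_{k<K}f(\tilde\Delta_{\tilde\imath+k})\le K\sup_u|uf'(u)|^2$.*

*Proof.* The ordered eigenvalues have density proportional to $\prod_{k<l}(x_l-x_k)^\beta e^{-a\sum x_k^2}$, for some $a>0$.

(a) Remove the factor belonging to the spacing in question. What remains is log-concave, so $q_N$ is log-concave by Prékopa's theorem on marginals.

Now fix the other eigenvalues and the midpoint $y$ of the pair, and let $u$ be its spacing. The factors $((x_l-y)^2-u^2/4)_+^\beta$ and the Gaussian weight are nonincreasing in $u$. Hence so is $q_N$. For $0<u\le b$, these two properties give
$$q_N(b)\le q_N(u)\le q_N(b)^2/q_N(2b).$$
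Weak convergence and monotonicity give $q_N(b)\to q(b)$ for each $b>0$. Let $N\to\infty$, and then $b\to0$.

(b) Write the density as $e^{-\mathcal H}$. The Brascamp–Lieb inequality [BL] states that $\operatorname{Var}F\le E\langle\nabla F,(\mathcal H'')^{-1}\nabla F\rangle$. Here
$$\langle v,\mathcal H''v\rangle\ge\sum_k(v_{k+1}-v_k)^2/\tilde\Delta_k^2.$$
The variance is therefore at most $E\sum\tilde\Delta_k^2f'(\tilde\Delta_k)^2$, summed over the $K$ spacings. ∎

## 9. Appendix: The Hypotheses for Band Matrices

Erdős and Riabov [ER1] treat real and complex matrices with arbitrary entry distributions and a general class of *admissible* band profiles. These profiles satisfy $S_{ab}\le C/W$ and decay beyond cyclic distance $W$. They include the block profile of [YY], which is the one in our abstract.

We use their one-resolvent local laws and their two-resolvent bound for traceless observables, in the following cases. Let $R(z)=(H-z)^{-1}$, let $m(z)$ be the Stieltjes transform of $\rho$, and put
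$$B_a=\operatorname{diag}(S_{ab}-N^{-1})_{b=1}^N.$$
Suppose that $W\ge N^{1/2+\varepsilon}$. Fix $\kappa,c>0$, and let
$$|\operatorname{Re}z|,|\operatorname{Re}w|\le2-\kappa,\qquad N^{-1+c}\le y=|\operatorname{Im}z|=|\operatorname{Im}w|\le(W/N)^2.$$
Then, w.o.p. and uniformly in $a,z,w$,
$$R_{aa}(z)-m(z)\prec(Ny)^{-1/2},\qquad\frac1N\operatorname{Tr}R(z)-m(z)\prec\frac1{Ny},\qquad\operatorname{Tr}R(z)B_aR(w)B_a\prec\frac N{W^2}.$$

Take $\delta=\min(\varepsilon,\frac12)$. The second estimate gives (H1) by the usual Helffer–Sjöstrand argument (see [EYY]), with the cutoff placed at height $N^{\delta-1}$. The first gives (H2), because $|u_k(a)|^2\le y\operatorname{Im}R_{aa}(\lambda_k+\mathrm iy)$.

Finally, the spectral theorem and the third estimate give
$$|u_k^*B_au_l|^2\le y^2\operatorname{Tr}\big[\operatorname{Im}R(\lambda_k+\mathrm iy)\,B_a\,\operatorname{Im}R(\lambda_l+\mathrm iy)\,B_a\big]\prec\frac{Ny^2}{W^2}.$$
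Choose $y=N^{-1+c}$ with $c$ arbitrarily small. Then $N|u_k^*B_au_l|\prec\sqrt N/W\le N^{-\delta}$, which is (H3). Theorem 1 now follows from Theorem 2. ∎
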